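\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\spt}{\operatorname{spt}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{How large can a set without parabolic differences be?}
\author{Claude}
\date{Autonomous unpublished manuscript}

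\begin{document}

\begin{abstract}
Kuca, Orponen and Sahlsten proved a continuous analogue of the Furstenberg--S\'ark\"ozy theorem: a compact set $K \subset \R^{2}$ whose Hausdorff dimension is close enough to $2$ contains two distinct points with difference of the form $(z,z^{2})$. We ask how large the dimension needs to be.

The threshold is not $\tfrac{3}{2}$, the value suggested by curvature. We construct a compact set of dimension $\tfrac{7}{4}$ with no such difference, and we prove that every Borel set of dimension greater than $1.751$ has one. If differences of the form $(z,2z^{2})$ are also accepted, the threshold is exactly $\tfrac{7}{4}$.

We also treat the paraboloid $(z,|z|^{2})$ in $\R^{n + 1}$. The threshold is exactly $n$ for every $n \geq 4$. For $n \in \{2,3\}$ it is within $0.002$ of $1 + \tfrac{3n}{4}$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

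\section{Introduction}

The Furstenberg--S\'ark\"ozy theorem \cite{Fu,Sa} says that a set of integers with positive density has a non-zero square among its differences. Its counterpart for fractals is the following result from \cite{KOS}.

\begin{thm}[Kuca--Orponen--Sahlsten]\label{t:KOS}
There exists $\epsilon > 0$ with the following property. If $K \subset \R^{2}$ is compact and $\Hd K \geq 2 - \epsilon$, then there are $p \in K$ and $z \neq 0$ such that $p + (z,z^{2}) \in K$.
\end{thm}

The theorem leaves open how large $\epsilon$ can be. That is the problem studied here, and we pose it in all dimensions.

\begin{definition}\label{d:free}
For $n \geq 1$ and a non-empty finite set $\Lambda \subset (0,\infty)$, write
\begin{displaymath}
\mathbb{P}_{\Lambda} := \{(z,\lambda|z|^{2}) : z \in \R^{n} \setminus \{0\}, \, \lambda \in \Lambda\} \subset \R^{n + 1}.
\end{displaymath}
A set $K \subset \R^{n + 1}$ is \emph{$\Lambda$-free} if $(K - K) \cap \mathbb{P}_{\Lambda} = \emptyset$. Let $\mathfrak{s}(n,\Lambda)$ be the supremum of $\Hd K$ over all $\Lambda$-free Borel sets $K \subset \R^{n + 1}$. We abbreviate $\mathfrak{s}(n) := \mathfrak{s}(n,\{1\})$.
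\end{definition}

Theorem \ref{t:KOS} states that $\mathfrak{s}(1) < 2$, and a horizontal line shows that $\mathfrak{s}(1) \geq 1$. There is a natural guess for the true value. Smooth measures on a parabola have Fourier decay of order $\tfrac{1}{2}$, so pairs whose difference lies near a fixed arc can be counted accurately once $\Hd K > \tfrac{3}{2}$. The same exponent is the threshold in the discrete minimal distance problem \cite{CPZ,Po}.

Our main result shows that this guess is wrong, and locates the threshold to within $10^{-3}$.

\begin{thm}\label{t:plane}
We have $\tfrac{7}{4} \leq \mathfrak{s}(1) \leq \tfrac{7}{4} + 10^{-3}$. More precisely:
\begin{itemize}
\item[(a)] If $K \subset \R^{2}$ is Borel and $\Hd K > 1.751$, then there are $p \in K$ and $z \neq 0$ such that $p + (z,z^{2}) \in K$.
\item[(b)] There is a compact set $K \subset \R^{2}$ with $\Hd K = \tfrac{7}{4}$ which contains no such pair.
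\end{itemize}
\end{thm}

We are not aware of an earlier example of dimension greater than $\tfrac{3}{2}$, or of an earlier upper bound close to $\tfrac{7}{4}$.

We have not been able to remove the last $10^{-3}$ in Theorem \ref{t:plane}; Remark \ref{r:gap} shows where it comes from. The gap does disappear when a second parabola is allowed.

\begin{thm}\label{t:two}
We have $\mathfrak{s}(1,\{1,2\}) = \tfrac{7}{4}$, and the supremum is attained by a compact set.
\end{thm}

\subsection{Higher dimensions}

The hyperplane $\R^{n} \times \{0\}$ is $\{1\}$-free, so $\mathfrak{s}(n) \geq n$. From $\R^{5}$ onwards, nothing does better.

\begin{thm}\label{t:high}
If $n \geq 4$, then $\mathfrak{s}(n) = n$. If $n \in \{2,3\}$, then
\begin{displaymath}
1 + \tfrac{3n}{4} \leq \mathfrak{s}(n) \leq 1 + \tfrac{3n}{4} + 0.002.
\end{displaymath}
\end{thm}

\subsection{The method}

Our examples develop an idea from the paper of D{\k a}browski, Orponen and Wang on heavy lines \cite{DOW}, and our proof of the upper bounds resembles one of its arguments.

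In \cite[Section 3]{DOW}, a normalised incidence count, called the \emph{incidence quotient}, is followed through a sequence of scales. It is roughly monotone for as long as the high frequencies in the high-low method of \cite{GSW} can be neglected. We count incidences between $K$ and the paraboloids $p + \mathbb{P}_{\Lambda}$, $p \in K$, and give short differences a singular weight. For a suitable weight, every frequency makes a non-negative contribution, so the quotient is exactly monotone. It then cannot tend to zero, which it must do if $K$ is $\Lambda$-free. The use of a positive Fourier transform to force a difference goes back to Delsarte \cite{De} and, for squares, to Kamae and Mend\`es France \cite{KM}.

The examples of \cite{DOW} are built from a grid which has been slightly sheared \cite[Appendix A]{DOW}. The shear makes the grid meet every vertical line and does no harm to its arithmetic structure. We need the same effect. An arithmetic building block on its own gives a free set of dimension almost $\tfrac{3}{2}$, whose projection to the horizontal axis has dimension only $\tfrac{1}{2}$. A shear fills up this projection and raises the dimension to almost $\tfrac{7}{4}$. The arithmetic block comes from Pohoata's idea \cite{Po} of using trace-zero integers in a totally real number field. We prove the version we need in Appendix \ref{s:block}.

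\subsection{Further literature}

Bruce and Pramanik \cite{BP} extended Theorem \ref{t:KOS} to a large class of curves in higher dimensions, again for sets of nearly full dimension. M\'ath\'e \cite{Ma} gave a general method for constructing large sets without prescribed polynomial patterns. Lower bounds for incidences via the high-low method were developed by Cohen, Pohoata and Zakharov \cite{CPZ}, who also discuss the relation of their work to Theorem \ref{t:KOS}.

\section{Notation and preliminaries}

\begin{notation}
By $A \lesssim B$ we mean that $A \leq CB$, where $C$ may depend on $n$, $\Lambda$ and the exponent $\alpha$ introduced below. Any further dependence is shown in a subscript. Frequencies are written as $\zeta = (\xi,\eta) \in \R^{n} \times \R$, and $\hat{\mu}(\zeta) := \int e^{i\zeta \cdot p} \, d\mu(p)$. Complex powers always refer to the principal branch. The cardinality of a finite set $X$ is $|X|$.
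\end{notation}

\begin{notation}\label{n:Phi}
Given $0 < \alpha \leq \tfrac{n}{4}$, we always write $\gamma := \tfrac{n}{2} - \alpha$, so that $\gamma \geq \alpha$. We define
\begin{equation}\label{e:Phi}
\Phi_{\alpha}(\rho) := \int_{0}^{1} \cos\left(\rho s - \tfrac{\pi \alpha}{2}\right) s^{\alpha - 1}(1 - s)^{\gamma - 1} \, ds, \qquad \rho \geq 0.
\end{equation}
\end{notation}

We need two standard facts about dimension. The first combines Frostman's lemma with the Fourier formula for energies; see \cite[Chapters 2 and 3]{Mat}.

\begin{lemma}\label{l:frostman}
Let $0 < \alpha < n + 1$, and let $K \subset \R^{n + 1}$ be a Borel set with $\Hd K > n + 1 - \alpha$. Then there is a probability measure $\mu$ with compact support contained in $K$ such that $\int |\hat{\mu}(\zeta)|^{2}|\zeta|^{-\alpha} \, d\zeta < \infty$.
\end{lemma}

The second is the mass distribution principle. If $K$ supports a probability measure $\nu$ with $\nu(B(p,r)) \leq Cr^{t}$ for all $p$ and all $r > 0$, then $\Hd K \geq t$.

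\section{A monotone incidence quotient}

All our upper bounds come from the following criterion.

\begin{proposition}\label{p:criterion}
Let $0 < \alpha \leq \tfrac{n}{4}$, and assume that
\begin{equation}\label{e:positive}
\sum_{\lambda \in \Lambda} \lambda^{-\alpha}\Phi_{\alpha}(\rho/\lambda) > 0 \qquad \text{for almost every } \rho > 0.
\end{equation}
Then $\mathfrak{s}(n,\Lambda) \leq n + 1 - \alpha$.
\end{proposition}

We will weight the paraboloid by $|z|^{-2\gamma}$. This weight is a superposition of Gaussians:
\begin{equation}\label{e:subord}
\Gamma(\gamma)|z|^{-2\gamma} = \int_{0}^{\infty} e^{-\tau|z|^{2}}\tau^{\gamma - 1} \, d\tau.
\end{equation}
For each Gaussian the relevant Fourier transform is explicit:
\begin{displaymath}
k_{\tau}(\xi,\eta) := \int_{\R^{n}} e^{i(\xi \cdot z + \eta|z|^{2})}e^{-\tau|z|^{2}} \, dz = \frac{\pi^{n/2}}{(\tau - i\eta)^{n/2}}\exp\left(-\frac{|\xi|^{2}}{4(\tau - i\eta)}\right).
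\end{displaymath}

\begin{lemma}\label{l:kernel}
Let $0 < \alpha \leq \tfrac{n}{4}$ and $\eta \neq 0$. Then
\begin{equation}\label{e:size}
\int_{0}^{\infty} |k_{\tau}(\xi,\eta)|\tau^{\gamma - 1} \, d\tau \lesssim (|\xi|^{2} + |\eta|)^{-\alpha}
\end{equation}
and
\begin{equation}\label{e:formula}
\Rea \int_{0}^{\infty} k_{\tau}(\xi,\eta)\tau^{\gamma - 1} \, d\tau = \pi^{n/2}|\eta|^{-\alpha}\Phi_{\alpha}\left(\frac{|\xi|^{2}}{4|\eta|}\right).
\end{equation}
\end{lemma}

\begin{proof}
Changing the sign of $\eta$ conjugates $k_{\tau}$, so we may assume that $\eta > 0$. We have
\begin{displaymath}
|k_{\tau}(\xi,\eta)| = \pi^{n/2}(\tau^{2} + \eta^{2})^{-n/4}\exp\left(-\frac{\tau|\xi|^{2}}{4(\tau^{2} + \eta^{2})}\right).
\end{displaymath}
The part of the integral in \eqref{e:size} with $\tau \geq \eta$ is therefore
\begin{displaymath}
\lesssim \int_{\eta}^{\infty} e^{-|\xi|^{2}/(8\tau)}\tau^{-\alpha - 1} \, d\tau \lesssim \min\{\eta^{-\alpha},|\xi|^{-2\alpha}\},
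\end{displaymath}
and the part with $\tau \leq \eta$ is
\begin{displaymath}
\lesssim \eta^{-n/2}\int_{0}^{\eta} e^{-\tau|\xi|^{2}/(8\eta^{2})}\tau^{\gamma - 1} \, d\tau \lesssim \eta^{-\alpha}\min\{1,\eta/|\xi|^{2}\}^{\gamma}.
\end{displaymath}
Since $\gamma \geq \alpha$, the last expression is at most $\min\{\eta^{-\alpha},|\xi|^{-2\alpha}\}$. This proves \eqref{e:size}.

For \eqref{e:formula}, write $\rho := |\xi|^{2}/(4\eta)$ and substitute $\tau = \eta t$. The integral becomes $\pi^{n/2}\eta^{-\alpha}J(\rho)$, where
\begin{displaymath}
J(\rho) := \int_{0}^{\infty} (t - i)^{-n/2}e^{-\rho/(t - i)}t^{\gamma - 1} \, dt.
\end{displaymath}
The integrand is holomorphic in the quadrant $\{\Rea t > 0, \, \Ima t < 0\}$, where $|t - i| \geq \max\{1,|t|\}$. It is $O(|t|^{\gamma - 1})$ near the origin and $O(|t|^{-1 - \alpha})$ at infinity. We may thus rotate the contour to $t = -iu$, $u > 0$. Substituting $s = 1/(1 + u)$ afterwards gives
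\begin{equation}\label{e:J}
J(\rho) = e^{i\pi\alpha/2}\int_{0}^{\infty} \frac{e^{-i\rho/(1 + u)}u^{\gamma - 1}}{(1 + u)^{n/2}} \, du = e^{i\pi\alpha/2}\int_{0}^{1} e^{-i\rho s}s^{\alpha - 1}(1 - s)^{\gamma - 1} \, ds.
\end{equation}
Hence $\Rea J = \Phi_{\alpha}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:criterion}]
Suppose that $K$ is a $\Lambda$-free Borel set with $\Hd K > n + 1 - \alpha$, and let $\mu$ be the measure from Lemma \ref{l:frostman}. Let $\varphi_{r}(w) := (2\pi r^{2})^{-(n + 1)/2}e^{-|w|^{2}/(2r^{2})}$. The \emph{incidence quotient} at scale $r > 0$ is
\begin{equation}\label{e:iota}
\iota(r) := \sum_{\lambda \in \Lambda} \iiint \varphi_{r}\big(p - q - (z,\lambda|z|^{2})\big) \, |z|^{-2\gamma} \, dz \, d\mu(p) \, d\mu(q).
\end{equation}
Let $\iota_{\tau}(r)$ be the same expression with $e^{-\tau|z|^{2}}$ in place of $|z|^{-2\gamma}$. By Fourier inversion,
\begin{equation}\label{e:iotatau}
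\iota_{\tau}(r) = (2\pi)^{-n - 1}\sum_{\lambda \in \Lambda} \int \Rea k_{\tau}(\xi,\lambda\eta) \, |\hat{\mu}(\zeta)|^{2}e^{-r^{2}|\zeta|^{2}/2} \, d\zeta.
\end{equation}
In particular, for every $r > 0$,
\begin{displaymath}
\iota_{\tau}(r) \leq b(\tau) := \sum_{\lambda \in \Lambda} \int |k_{\tau}(\xi,\lambda\eta)||\hat{\mu}(\zeta)|^{2} \, d\zeta.
\end{displaymath}
Note that $|\xi|^{2} + |\eta| \gtrsim \min\{|\zeta|^{2},|\zeta|\}$. From \eqref{e:size}, the inequality $2\alpha < n + 1$ and the choice of $\mu$, we obtain
\begin{equation}\label{e:finite}
\int_{0}^{\infty} b(\tau)\tau^{\gamma - 1} \, d\tau \lesssim \int_{|\zeta| \leq 1} |\zeta|^{-2\alpha} \, d\zeta + \int_{|\zeta| \geq 1} |\hat{\mu}(\zeta)|^{2}|\zeta|^{-\alpha} \, d\zeta < \infty.
\end{equation}

\subsubsection*{The quotient increases as the scale decreases}
Integrate \eqref{e:iotatau} against $\tau^{\gamma - 1} \, d\tau$. Fubini's theorem applies by \eqref{e:finite}. Using \eqref{e:subord} and \eqref{e:formula}, we find that
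\begin{displaymath}
\iota(r) = c\int |\eta|^{-\alpha}\left[\sum_{\lambda \in \Lambda} \lambda^{-\alpha}\Phi_{\alpha}\left(\frac{|\xi|^{2}}{4\lambda|\eta|}\right)\right]|\hat{\mu}(\zeta)|^{2}e^{-r^{2}|\zeta|^{2}/2} \, d\zeta,
\end{displaymath}
where $c = c(n,\alpha) > 0$. By \eqref{e:positive}, the bracket is positive for almost every $\zeta$. Also $\hat{\mu} \neq 0$ near the origin. Therefore
\begin{equation}\label{e:monotone}
\iota(r) \geq \iota(1) > 0, \qquad 0 < r \leq 1.
\end{equation}

\subsubsection*{The quotient tends to zero}
Fix $\Delta > 0$, and split the integral \eqref{e:iota} into the parts $|z| \leq \Delta$ and $|z| > \Delta$. If $0 < |z| \leq \Delta$, then
\begin{displaymath}
\int_{\Delta^{-2}}^{\infty} e^{-\tau|z|^{2}}\tau^{\gamma - 1} \, d\tau \geq |z|^{-2\gamma}\int_{1}^{\infty} e^{-u}u^{\gamma - 1} \, du \gtrsim |z|^{-2\gamma}.
\end{displaymath}
Since $\varphi_{r} \geq 0$, the first part is consequently
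\begin{displaymath}
\lesssim \int_{\Delta^{-2}}^{\infty} \iota_{\tau}(r)\tau^{\gamma - 1} \, d\tau \leq \int_{\Delta^{-2}}^{\infty} b(\tau)\tau^{\gamma - 1} \, d\tau.
\end{displaymath}
This bound does not depend on $r$. By \eqref{e:finite}, we can fix $\Delta$ so small that the first part is at most $\iota(1)/2$ for every $r > 0$.

The compact set $\spt \mu - \spt \mu$ is disjoint from the closed set $\{(z,\lambda|z|^{2}) : |z| \geq \Delta, \, \lambda \in \Lambda\}$, because $K$ is $\Lambda$-free. So there is $c' > 0$ such that
\begin{displaymath}
|p - q - (z,\lambda|z|^{2})| \geq c'(1 + |z|), \qquad p,q \in \spt \mu, \, |z| \geq \Delta, \, \lambda \in \Lambda.
\end{displaymath}
The second part is thus $\lesssim_{\Delta} r^{-n - 1}\int e^{-(c')^{2}(1 + |z|)^{2}/(2r^{2})} \, dz$, which tends to $0$ as $r \to 0$. It follows that $\iota(r) < \iota(1)$ for small $r$, contradicting \eqref{e:monotone}.
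\end{proof}

\section{Application to the upper bounds}

It remains to verify \eqref{e:positive} with $\alpha$ as large as possible.

\subsection{The case $n \geq 4$}

Take $\alpha = 1$, so that $\gamma = \tfrac{n}{2} - 1 \geq 1$ and
\begin{displaymath}
\Phi_{1}(\rho) = \int_{0}^{1} \sin(\rho s)(1 - s)^{\gamma - 1} \, ds.
\end{displaymath}
If $n = 4$, this equals $(1 - \cos \rho)/\rho$. If $n \geq 5$, integration by parts shows that it equals
\begin{displaymath}
\frac{\gamma - 1}{\rho}\int_{0}^{1} (1 - \cos(\rho s))(1 - s)^{\gamma - 2} \, ds.
\end{displaymath}
In both cases $\Phi_{1} > 0$ almost everywhere, and Proposition \ref{p:criterion} gives $\mathfrak{s}(n) \leq n$. Together with the hyperplane, this proves the first statement of Theorem \ref{t:high}.

\subsection{The two endpoints}

For the rest of this section $n \in \{1,2,3\}$, and
\begin{displaymath}
\alpha = \tfrac{n}{4} - \epsilon, \qquad \gamma = \tfrac{n}{4} + \epsilon, \qquad 0 < \epsilon \leq 0.002.
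\end{displaymath}
In particular $0 < \alpha < \gamma < 1$. Small values of $\rho$ cause no difficulty:
\begin{equation}\label{e:small}
\Phi_{\alpha}(\rho) > 0, \qquad 0 \leq \rho < \tfrac{\pi}{2}(1 + \alpha),
\end{equation}
since the cosine in \eqref{e:Phi} is positive in this range.

For larger $\rho$ we separate the contributions of the endpoints $s = 0$ and $s = 1$. Let $T_{a}$ be a random variable with density $t^{a - 1}e^{-t}/\Gamma(a)$ on $(0,\infty)$. Thus $\E T_{a} = a$ and $\E T_{a}^{2} = a(a + 1)$. For $a,b \in (0,1)$ and $\rho > 0$, define
\begin{displaymath}
E_{a,b} := \E\big[(1 + iT_{a}/\rho)^{b - 1}\big] \quad \text{and} \quad \Theta := \frac{\Gamma(\gamma)}{\Gamma(\alpha)}\rho^{-2\epsilon}.
\end{displaymath}

\begin{lemma}\label{l:endpoints}
For all $\rho > 0$,
\begin{equation}\label{e:endpoints}
F(\rho) := \frac{\rho^{\alpha}\Phi_{\alpha}(\rho)}{\Gamma(\alpha)} = \Rea\left(E_{\alpha,\gamma} + \Theta e^{i(\rho - \pi n/4)}E_{\gamma,\alpha}\right).
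\end{equation}
Moreover, the following estimates hold:
\begin{align}
|E_{a,b} - 1| & \leq a(1 - b)/\rho, \label{e:E1}\\
\Rea E_{a,b} & \geq 1 - a(a + 1)(1 - b)(2 - b)/(2\rho^{2}), \label{e:E2}\\
|E_{\gamma,\alpha} - E_{\alpha,\gamma}| & \leq 2\epsilon/\rho, \label{e:E3}\\
\log(1/\Theta) & \geq 2\epsilon(1/\gamma - 0.43 + \log \rho). \label{e:E4}
\end{align}
\end{lemma}

\begin{proof}
The last integrand in \eqref{e:J} is holomorphic in the half-strip $\{0 < \Rea s < 1, \, \Ima s < 0\}$, and it decays exponentially as $\Ima s \to -\infty$. Moving the contour to the rays $s = -iy$ and $s = 1 - iy$, $y > 0$, gives
\begin{displaymath}
J(\rho) = \int_{0}^{\infty} e^{-\rho y}y^{\alpha - 1}(1 + iy)^{\gamma - 1} \, dy + e^{i(\pi n/4 - \rho)}\int_{0}^{\infty} e^{-\rho y}y^{\gamma - 1}(1 - iy)^{\alpha - 1} \, dy.
\end{displaymath}
The first integral is $\Gamma(\alpha)\rho^{-\alpha}E_{\alpha,\gamma}$, and the second is the complex conjugate of $\Gamma(\gamma)\rho^{-\gamma}E_{\gamma,\alpha}$. Taking real parts proves \eqref{e:endpoints}.

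For $b \in (0,1)$ and $y \in \R$, the function $h_{b}(y) := (1 + iy)^{b - 1}$ satisfies
\begin{displaymath}
|h_{b}| \leq 1, \quad |h_{b}'| \leq 1 - b, \quad |h_{b}''| \leq (1 - b)(2 - b), \quad h_{b}(0) = 1, \quad \Rea h_{b}'(0) = 0.
\end{displaymath}
Hence \eqref{e:E1} and \eqref{e:E2} follow from Taylor's theorem.

To prove \eqref{e:E3}, realise $T_{\gamma}$ as $T_{\alpha} + T_{2\epsilon}$ with independent summands. Then
\begin{displaymath}
\E|h_{\alpha}(T_{\gamma}/\rho) - h_{\alpha}(T_{\alpha}/\rho)| \leq 2\epsilon(1 - \alpha)/\rho.
\end{displaymath}
Further, $h_{\alpha} = h_{\gamma}h_{1 - 2\epsilon}$, so $|h_{\alpha}(y) - h_{\gamma}(y)| \leq 2\epsilon|y|$. This gives
\begin{displaymath}
\E|h_{\alpha}(T_{\alpha}/\rho) - h_{\gamma}(T_{\alpha}/\rho)| \leq 2\epsilon\alpha/\rho,
\end{displaymath}
and \eqref{e:E3} is the sum of the two bounds.

Finally, the function $\psi := \Gamma'/\Gamma$ is increasing, and $\psi(2) = 0.4227\ldots$. For $x \in [\alpha,\gamma]$ we therefore have $\psi(x) = \psi(x + 1) - 1/x \leq 0.43 - 1/\gamma$. Integrating over $[\alpha,\gamma]$ yields \eqref{e:E4}.
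\end{proof}

\subsection{One paraboloid}

The next proposition, combined with Proposition \ref{p:criterion}, proves Theorem \ref{t:plane}(a) and the remaining upper bounds in Theorem \ref{t:high}.

\begin{proposition}\label{p:one}
Let $\epsilon = 0.001$ if $n = 1$, and $\epsilon = 0.002$ if $n \in \{2,3\}$. Then $\Phi_{\alpha}(\rho) > 0$ for all $\rho \geq 0$.
\end{proposition}

\begin{proof}
Let $\rho_{0}$ and $u$ be as in the table below, and set
\begin{displaymath}
A := \frac{u^{2}}{2 \cdot 0.94^{2}} + \frac{2\epsilon}{0.94\rho_{0}}, \qquad B := 2\epsilon\left(\frac{1}{\gamma} - 0.43 + \log \rho_{0}\right).
\end{displaymath}
\begin{displaymath}
\begin{array}{c|cccccc}
n & \alpha & \gamma & \rho_{0} & u & A & B\\ \hline
1 & 0.249 & 0.251 & 1.96 & 0.096 & < 0.0064 & > 0.0084\\
2 & 0.498 & 0.502 & 2.35 & 0.106 & < 0.0082 & > 0.0096\\
3 & 0.748 & 0.752 & 2.74 & 0.068 & < 0.0042 & > 0.0076
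\end{array}
\end{displaymath}
In each row $\rho_{0} < \tfrac{\pi}{2}(1 + \alpha)$, so by \eqref{e:small} we may assume that $\rho \geq \rho_{0}$. Then \eqref{e:E1} gives $|\Ima E_{\alpha,\gamma}| \leq u$, and \eqref{e:E2} gives $R := \Rea E_{\alpha,\gamma} \geq 0.94$. By \eqref{e:E3},
\begin{displaymath}
|E_{\gamma,\alpha}| \leq \sqrt{R^{2} + u^{2}} + 2\epsilon/\rho_{0} \leq R(1 + A).
\end{displaymath}
On the other hand, \eqref{e:E4} shows that $1/\Theta \geq e^{B} > 1 + A$. Thus $\Theta|E_{\gamma,\alpha}| < R$, and $F(\rho) > 0$ by \eqref{e:endpoints}.
\end{proof}

\begin{remark}\label{r:gap}
Proposition \ref{p:one} is false for $\epsilon = 0$. If $n = 1$ and $\alpha = \tfrac{1}{4}$, then Poisson's integral for the Bessel function $J_{-1/4}$ shows that $\Phi_{\alpha}(\rho)$ is a positive multiple of
\begin{displaymath}
\rho^{1/4}\cos\left(\tfrac{\rho}{2} - \tfrac{\pi}{8}\right)J_{-1/4}\left(\tfrac{\rho}{2}\right).
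\end{displaymath}
The zeros of the two oscillating factors almost coincide, but not quite: the first ones are at $\rho \approx 3.93$ and $\rho \approx 4.01$. Between them $\Phi_{1/4}$ is slightly negative. We expect that $\mathfrak{s}(1) = \tfrac{7}{4}$, but Proposition \ref{p:criterion} cannot prove it.
\end{remark}

\subsection{Two parabolas}

A second parabola removes the obstruction in Remark \ref{r:gap}, because the two kernels are never close to zero at the same time.

\begin{proposition}\label{p:two}
Let $n = 1$ and $0 < \epsilon \leq 0.001$. Then \eqref{e:positive} holds for $\Lambda = \{1,2\}$. Consequently $\mathfrak{s}(1,\{1,2\}) \leq \tfrac{7}{4}$.
\end{proposition}

\begin{proof}
The sum in \eqref{e:positive} equals $\Gamma(\alpha)\rho^{-\alpha}[F(\rho) + F(\rho/2)]$. For $\rho \leq 1.96$ it is positive by \eqref{e:small}.

Write $c(\rho) := \max\{0,-\cos(\rho - \tfrac{\pi}{4})\}$. If $\rho \geq \tfrac{1}{2}$, then $\Theta \leq 1$ by \eqref{e:E4}. Also $\alpha(1 - \gamma) + \gamma(1 - \alpha) = \tfrac{3}{8} + 2\epsilon^{2} \leq 0.376$. Hence \eqref{e:endpoints} and \eqref{e:E1} give $F(\rho) \geq 1 - c(\rho) - 0.376/\rho$ for $\rho \geq \tfrac{1}{2}$, and so
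\begin{equation}\label{e:sum}
F(\rho) + F(\rho/2) \geq 2 - c(\rho) - c(\rho/2) - 1.128/\rho, \qquad \rho \geq 1.
\end{equation}
If $1.96 \leq \rho \leq 3.9$, then $c(\rho/2) = 0$, and the right hand side of \eqref{e:sum} is at least $1 - 1.128/1.96 > 0$.

Let $\rho \geq 3.9$. If $c(\rho/2) > 1/\sqrt{2}$, then $\rho/2 \in (\pi,\tfrac{3\pi}{2})$ modulo $2\pi$. In that case $\rho \in (0,\pi)$ modulo $2\pi$, and $c(\rho) \leq 1/\sqrt{2}$. So one of the numbers $c(\rho),c(\rho/2)$ is always at most $1/\sqrt{2}$, and the right hand side of \eqref{e:sum} is at least
\begin{displaymath}
1 - 1/\sqrt{2} - 1.128/3.9 > 0.003.
\end{displaymath}
This proves \eqref{e:positive}. Proposition \ref{p:criterion} now gives $\mathfrak{s}(1,\{1,2\}) \leq \tfrac{7}{4} + \epsilon$, and we let $\epsilon \to 0$.
\end{proof}

\section{Examples}

\begin{thm}\label{t:example}
Let $n \in \{1,2,3\}$. There is a compact $\{1,2\}$-free set $K \subset \R^{n + 1}$ with $\Hd K \geq 1 + \tfrac{3n}{4}$.
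\end{thm}

For $n = 1$, Proposition \ref{p:two} forces this set to have dimension exactly $\tfrac{7}{4}$. Theorem \ref{t:example} therefore completes the proofs of Theorems \ref{t:plane}, \ref{t:two} and \ref{t:high}.

\subsection{The building block}

Fix an integer $d \geq 3$, and let $0 < \delta \leq 10^{-3}$ be sufficiently small in terms of $d$. In Appendix \ref{s:block} we construct finite sets $X \subset [-1,1]^{n}$ and $Y \subset [-1,1]$ with the following properties.
\begin{itemize}
\item[(B1)] $|X| \gtrsim_{d} \delta^{-n/2}$ and $|Y| \gtrsim_{d} \delta^{-1 + 1/d}$.
\item[(B2)] If $(x,y),(x',y') \in X \times Y$ are distinct and $\lambda \in \{1,2\}$, then
\begin{displaymath}
\big|y - y' - \lambda|x - x'|^{2}\big| \geq 200\delta.
\end{displaymath}
\end{itemize}
Taking $x = x'$ in (B2) shows that $Y$ is $200\delta$-separated. Taking $y = y'$ and recalling that $n \leq 3$ shows that $X$ is $8\sqrt{\delta}$-separated in the norm $\|\cdot\|_{\infty}$.

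\subsection{The general idea}

The set $\mathbb{P}_{\Lambda}$ is invariant under the dilations $D_{r}(x,y) := (rx,r^{2}y)$, $r > 0$. We therefore build a self-affine set whose pieces are translates of $D_{\delta}K$. Near each point of $X \times Y$ there is room for a vertical stack of about $\delta^{-1}$ pieces.

If the pieces are placed exactly above each other, the result is a product set of dimension at most $1 + \tfrac{n}{2}$. However, each piece may be moved horizontally by up to its own width without creating a forbidden difference. We choose these displacements so that they fill the gaps left by the copy of $X$ in the next generation. The horizontal projection then becomes almost full-dimensional. This is the counterpart of the shear in \cite[Appendix A]{DOW}.

\subsection{The set $K_{d,\delta}$}

Define
\begin{displaymath}
V_{0} := \{y + 200\delta^{2}j : y \in Y, \, j \in \Z, \, 0 \leq j \leq (200\delta)^{-1}\} \quad \text{and} \quad G := (200\delta\Z)^{n} \cap [0,\sqrt{\delta}]^{n}.
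\end{displaymath}
The set $V_{0}$ is $200\delta^{2}$-separated. Each $v \in V_{0}$ lies in $[y,y + \delta]$ for a unique $y = y(v) \in Y$. Moreover,
\begin{displaymath}
|V_{0}| \gtrsim_{d} \delta^{-2 + 1/d} \quad \text{and} \quad \delta^{-n/2} \lesssim |G| \lesssim \delta^{-n/2}.
\end{displaymath}
Since $n \leq 3$ and $d \geq 3$, we have $|V_{0}| \geq |G|$ for small $\delta$. So we can choose $V \subset V_{0}$ with $|V| \geq |V_{0}|/2$, and a map $g \colon V \to G$ which takes every value exactly $|V|/|G|$ times.

The separation of $X$, together with $7\sqrt{\delta} \geq 200\delta$, gives
\begin{equation}\label{e:sep}
\|(x + w) - (x' + w')\|_{\infty} \geq 200\delta \qquad \text{for distinct } (x,w),(x',w') \in X \times G.
\end{equation}

Let $K_{d,\delta}$ be the attractor of the affine contractions
\begin{displaymath}
S_{x,v}(p) := (x + \delta g(v),v) + D_{\delta}p, \qquad (x,v) \in X \times V.
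\end{displaymath}
Each of them maps $Q := [-2,2]^{n + 1}$ into itself, so $K_{d,\delta}$ is a compact subset of $Q$.

\begin{proposition}\label{p:free}
The set $K_{d,\delta}$ is $\{1,2\}$-free.
\end{proposition}

\begin{proof}
Consider two distinct points of $K_{d,\delta}$, and the first place where their codings differ. Their difference has the form $D_{\delta}^{k}(z,h)$, where $k \geq 0$ and
\begin{displaymath}
(z,h) = S_{x,v}(p) - S_{x',v'}(p'), \qquad p,p' \in Q, \quad (x,v) \neq (x',v').
\end{displaymath}
It suffices to show that $h \neq \lambda|z|^{2}$ for $\lambda \in \{1,2\}$. By the definition of the maps,
\begin{displaymath}
\|z - (x - x')\|_{\infty} \leq 5\delta \quad \text{and} \quad |h - (v - v')| \leq 4\delta^{2}.
\end{displaymath}
Write $y := y(v)$ and $y' := y(v')$.

Suppose first that $(x,y) \neq (x',y')$. We have $|h - (y - y')| \leq 2\delta$. Since $\|z\|_{\infty} \leq 4$ and $\|x - x'\|_{\infty} \leq 2$, we also have $\big||z|^{2} - |x - x'|^{2}\big| \leq 30n\delta \leq 90\delta$. Now (B2) gives
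\begin{displaymath}
\big|h - \lambda|z|^{2}\big| \geq 200\delta - 2\delta - 180\delta > 0.
\end{displaymath}

Suppose next that $(x,y) = (x',y')$. Then $v \neq v'$, so $|h| \geq 196\delta^{2}$. But $\lambda|z|^{2} \leq 2n(5\delta)^{2} \leq 150\delta^{2}$.
\end{proof}

\begin{proposition}\label{p:dim}
We have
\begin{displaymath}
\Hd K_{d,\delta} \geq t := \frac{\log(|V||X|^{2}|G|)}{2\log(1/\delta)}.
\end{displaymath}
In particular, $\Hd K_{d,\delta} \geq 1 + \tfrac{3n}{4} - \tfrac{1}{d}$ if $\delta$ is small enough in terms of $d$.
\end{proposition}

\begin{proof}
The point of $K_{d,\delta}$ with coding $(x_{i},v_{i})_{i \geq 1}$ is
\begin{displaymath}
\Big(\sum_{i \geq 1} \delta^{i - 1}e_{i}, \, \sum_{i \geq 1} \delta^{2(i - 1)}v_{i}\Big), \qquad e_{1} := x_{1}, \quad e_{i} := x_{i} + g(v_{i - 1}) \text{ for } i \geq 2.
\end{displaymath}
Let $\nu$ be the distribution of this point when all the $x_{i} \in X$ and $v_{i} \in V$ are chosen independently and uniformly.

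Note that $e_{i} \in X + G$, $\|e_{i}\|_{\infty} \leq 2$ and $|v_{i}| \leq 2$. If two sequences $(e_{i})$ first differ at the index $j$, then by \eqref{e:sep} the horizontal coordinates are at distance at least $200\delta^{j} - 8\delta^{j}$. If two sequences $(v_{i})$ first differ at the index $j$, then the vertical coordinates are at distance at least $200\delta^{2j} - 8\delta^{2j}$.

Consequently, for $k \geq 1$, all codings of points in a given ball of radius $\delta^{2k}$ share the digits $v_{1},\ldots,v_{k}$ and $e_{1},\ldots,e_{2k}$. By \eqref{e:sep}, they then share
\begin{displaymath}
v_{1},\ldots,v_{k}, \qquad x_{1},\ldots,x_{2k}, \qquad g(v_{k + 1}),\ldots,g(v_{2k - 1}).
\end{displaymath}
These random variables are independent, and uniformly distributed on $V$, $X$ and $G$, respectively. Thus
\begin{displaymath}
\nu(B(p,\delta^{2k})) \leq |V|^{-k}|X|^{-2k}|G|^{-(k - 1)} = |G|\delta^{2kt}, \qquad p \in \R^{n + 1}.
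\end{displaymath}
It follows that $\nu(B(p,r)) \lesssim_{\delta} r^{t}$ for all $r > 0$, and hence $\Hd K_{d,\delta} \geq t$.

Finally, $|V||X|^{2}|G| \gtrsim_{d} \delta^{-(2 - 1/d) - n - n/2}$. So $t \geq 1 + \tfrac{3n}{4} - \tfrac{1}{2d} - o(1)$ as $\delta \to 0$.
\end{proof}

\subsection{Reaching the endpoint}

\begin{proof}[Proof of Theorem \ref{t:example}]
For each $d \geq 3$, Propositions \ref{p:free} and \ref{p:dim} provide a compact $\{1,2\}$-free set $K_{d} \subset Q$ with $\Hd K_{d} \geq 1 + \tfrac{3n}{4} - \tfrac{1}{d}$. Let $r_{d} := 10^{-d}$ and
\begin{displaymath}
K := \{0\} \cup \bigcup_{d \geq 3} D_{r_{d}}\big(K_{d} + (0,100)\big).
\end{displaymath}
Then $K$ is compact, and $\Hd K \geq 1 + \tfrac{3n}{4}$.

Each piece of $K$ is $\{1,2\}$-free. Let $(z,h)$ be the difference, in either order, between a point of the piece with index $d$ and a point which is the origin or lies in a later piece. Then $|h| \geq 96r_{d}^{2}$, whereas $2|z|^{2} \leq 2n(2.2r_{d})^{2} < 30r_{d}^{2}$. So $K$ is $\{1,2\}$-free.
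\end{proof}

\appendix

\section{Construction of the building block}\label{s:block}

We construct the sets $X,Y$ satisfying (B1)--(B2). The idea, due to Pohoata \cite{Po}, is that in a totally real field a non-zero sum of squares has positive trace. Such a sum therefore cannot be a difference of two elements of trace zero.

Let $L$ be a totally real number field of degree $d$. For example, take the subfield of degree $d$ of $\mathbb{Q}(\cos(2\pi/\ell))$, where $\ell \equiv 1 \pmod{2d}$ is a prime. Let $\mathcal{O}$ be the ring of integers of $L$, let $\sigma_{1},\ldots,\sigma_{d} \colon L \to \R$ be the embeddings, and write $\Tr := \sigma_{1} + \cdots + \sigma_{d}$. Define $M$ by
\begin{displaymath}
26^{1 - d}M^{-2d} = 200\delta,
\end{displaymath}
and note that $M \geq 1$ if $\delta$ is small. Set
\begin{align*}
\mathcal{A} & := \{a \in \mathcal{O} : |\sigma_{i}(a)| \leq M \text{ for all } i\},\\
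\mathcal{B} & := \{b \in \mathcal{O} : \Tr b = 0 \text{ and } |\sigma_{i}(b)| \leq M^{2} \text{ for all } i\},
\end{align*}
and
\begin{displaymath}
X := \big(M^{-1}\sigma_{1}(\mathcal{A})\big)^{n} \subset [-1,1]^{n}, \qquad Y := M^{-2}\sigma_{1}(\mathcal{B}) \subset [-1,1].
\end{displaymath}

The map $(\sigma_{1},\ldots,\sigma_{d})$ sends $\mathcal{O}$ onto a lattice of rank $d$ in $\R^{d}$, and the elements of trace zero form a sublattice of rank $d - 1$. Hence $|\mathcal{A}| \gtrsim_{d} M^{d}$ and $|\mathcal{B}| \gtrsim_{d} M^{2(d - 1)}$. Since $\sigma_{1}$ is injective and $M \gtrsim_{d} \delta^{-1/(2d)}$, property (B1) follows.

To check (B2), let $(x,y) \neq (x',y')$ correspond to $(a,b),(a',b') \in \mathcal{A}^{n} \times \mathcal{B}$. For $\lambda \in \{1,2\}$, consider
\begin{displaymath}
\beta := b - b' - \lambda\sum_{k = 1}^{n} (a_{k} - a_{k}')^{2} \in \mathcal{O}.
\end{displaymath}
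If $a \neq a'$, then $\Tr \beta = -\lambda\sum_{i,k} \sigma_{i}(a_{k} - a_{k}')^{2} < 0$. If $a = a'$, then $\beta = b - b' \neq 0$. In both cases $\beta$ is a non-zero algebraic integer, so $\prod_{i} |\sigma_{i}(\beta)| \geq 1$. Since $|\sigma_{i}(\beta)| \leq (2 + 8n)M^{2} \leq 26M^{2}$ for every $i$, we conclude that
\begin{displaymath}
\big|y - y' - \lambda|x - x'|^{2}\big| = M^{-2}|\sigma_{1}(\beta)| \geq M^{-2}(26M^{2})^{1 - d} = 200\delta.
\end{displaymath}
This is (B2).

\end{document}
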